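# Eulerian chaos for the two-dimensional stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Navier–Stokes equations on the torus, without truncation and with additive white-in-time noise, can have a positive top Lyapunov exponent for their unique stationary measure. This happens at every sufficiently small viscosity, for explicit forces converging to Kolmogorov's force and spatially homogeneous noise of vanishing amplitude. The proof combines an analysis of a viscous critical layer with a general finite-time criterion for positivity of the exponent.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(x,y)$, consider the vorticity equation

$$d\omega=(\nu\Delta\omega-u\cdot\nabla\omega+f)\,dt+Q\,dW,\qquad u=\nabla^\perp\Delta^{-1}\omega. \tag{1}$$

The phase space $H$ consists of the mean-zero functions in $L^2$ of normalized Lebesgue measure. Its norm is $\|\cdot\|$, and $\|a\|_r=\|(-\Delta)^{r/2}a\|$. The force $f$ is deterministic and steady. The process $W$ is a cylindrical Wiener process on $H$, and $Q$ is a Fourier multiplier with symbol $\sigma_k=\sigma_{-k}>0$.

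For the forces considered below, (1) has a unique stationary measure, and this measure is mixing [15, Ch. 3]. Let $(\omega_t)_{t\in\mathbb R}$ be the stationary solution. Let $J_{r,t}$ be the derivative of the flow from time $r$ to time $t$, and put $X(t)=\log\|J_{0,t}\|_{H\to H}$. By Kingman's theorem, almost surely,

$$\lambda_1:=\lim_{t\to\infty}X(t)/t=\inf_{t>0}\mathbb E X(t)/t.$$

The flow is said to exhibit *Eulerian chaos* if $\lambda_1>0$.

### Previous results

Kuksin–Shirikyan [14], E–Mattingly–Sinai [9] and Bricmont–Kupiainen–Lefevere [6] proved uniqueness of the stationary state when sufficiently many modes are forced, and [6] proved exponential mixing. Hairer–Mattingly [11] reduced the number of forced modes to four. These theorems hold for laminar and turbulent flows alike. They do not say whether the stationary state is chaotic. The best results known to us on that question are the following.

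- Bedrossian–Blumenthal–Punshon-Smith [3] proved chaos of particle trajectories. This does not imply $\lambda_1>0$.
- Bedrossian–Punshon-Smith [5], building on [4], proved $\lambda_1>0$ for Galerkin truncations at small viscosity, with a threshold depending on the truncation. Hairer–Stacy [13] treat instability of truncations with degenerate forcing.
- For the full equation with power-law noise, Hairer–Punshon-Smith–Rosati–Yi [12] proved $\lambda_1>-\infty$. Lian–Liu–Lu [16] and Punshon-Smith–Rosati [20] proved the Furstenberg–Khasminskii formula. The latter authors describe the positivity problem as "widely open for SPDEs".
- Without noise, Cadiot [7] gave a computer-assisted construction of a homoclinic tangle at $\nu=0.038$ in a symmetry class. This yields a chaotic invariant set, but does not describe typical solutions.

### New results

**Theorem 1.** *There is an absolute constant $\varepsilon>0$ with the following property. Fix an integer $\alpha\ge12$ and numbers $\kappa\ge10$, $\Lambda>0$. There exist $S,\nu_0>0$ such that the following holds for every $0<\nu<\nu_0$. Put $N=\nu^{-2/3}$ and suppose that*

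$$f=\cos y+S\nu^2\sum_{\varepsilon N\le j\le2\varepsilon N}\sin 2jy+f_1,\qquad \|f_1\|_{\alpha-1}\le\nu^{10},$$

$$\sigma_{(\pm1,0)}=\nu^{5/6},\qquad \nu^\kappa\le|k|^\alpha\sigma_k\le\nu^{10}\quad\text{for all other }k\neq0.$$

*Then $\lambda_1\ge\Lambda\nu>0$.*

To our knowledge, this is the first proof of Eulerian chaos for a uniquely ergodic, untruncated stochastic Navier–Stokes equation. The Reynolds number is of order $\nu^{-2}$. As $\nu\to0$, the noise vanishes and $f\to\cos y$ in $C^1$. For the limiting force, every solution converges to the laminar flow, at every viscosity [18].

The force in Theorem 1 depends on $\nu$ and has a deterministic part, and the noise acts on every mode. We do not prove the conjecture that $\lambda_1>0$ for $f=0$, fixed $Q$ and all small $\nu$.

The second theorem applies to arbitrary steady forces. It shows that, up to an explicit error, growth observed in finite time is never lost later.

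**Theorem 2.** *Let $\nu=1$, let $\alpha\ge12$ be an integer, and let $\Gamma\ge2$. Suppose that $\|f\|_{\alpha-1}\le\Gamma$ and $\Gamma^{-1}\le|k|^\alpha\sigma_k\le\Gamma$. There is $C=C(\alpha)$ such that for all integers $T\ge1$:*

*(a) $\ \mathbb EX(T)\le T\max(\lambda_1,0)+C\log\Gamma$.*

*(b) If $\mathbb P(|X(t)|>A)\le\Gamma^{-C}$ for all $t\in[0,1]$, then $\|X(T)\|_{L^2(\mathbb P)}\le CT(A+\log\Gamma)$.*

In particular, $\lambda_1>0$ if and only if $\mathbb EX(T)>C\log\Gamma$ for some integer $T$.

### Ideas of the proof

The modes $\cos x,\sin x$ form a wave on the Kolmogorov shear. Its speed is determined in layers of width $1/N$ around $y=0,\pi$. The small term in $f$ makes this speed depend on the amplitude of the wave, an effect familiar from formal nonlinear critical-layer theory. Noise then produces shear-induced chaos, a mechanism known in finite dimensions [17, 8, 2].

We control the flow globally with the energy–enstrophy functional of [18], and we analyze the layer with the Fourier recurrence of Meshalkin–Sinai [19]. Growth in the reduced model follows from a time-dependent form of the Fisher information identity of [4].

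A reduction is not enough by itself, because rare events might send tangent vectors to high frequencies, where they decay arbitrarily fast. Theorem 2 excludes this. It plays the role of the finite-scale criteria for Schrödinger cocycles [10], and its proof does not use the projective process.

## 2. Standard estimates

Write $\{a,b\}=\partial_xa\,\partial_yb-\partial_ya\,\partial_xb$, and recall that $\int a\{b,c\}=\int b\{c,a\}$. Set

$$B(a,b)=\{\Delta^{-1}a,b\},\qquad L_av=B(a,v)+B(v,a).$$

Then $u\cdot\nabla\omega=B(\omega,\omega)$. For $\nu=1$, $J$ is the solution operator of $\partial_tv=\Delta v-L_\omega v$.

In Sections 2 and 3 we assume the hypotheses of Theorem 2 and put $s=\alpha-1$. Constants depend only on $\alpha$, and we may assume that $\Gamma$ is large. The Sobolev product estimates give, for integers $0\le r\le s$,

$$\|L_av\|_{-1}\le C\|a\|_{1/2}\|v\|,\qquad \|L_av\|_{r-1}+\|L_a^*v\|_{r-1}\le C\|a\|_{\max(r,3)}\|v\|_r. \tag{2}$$

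Itô's formula for $\|\omega\|^2$ gives the usual enstrophy bound [15, Ch. 2]:

$$\mathbb E\exp\Big(c\Gamma^{-2}\Big[\sup_{[0,1]}\|\omega\|^2+\int_0^1\|\omega\|_1^2\Big]\Big)\le C. \tag{3}$$

The variable $M=\Gamma+\sup_{|t|\le1}\|\omega_t\|_s$ satisfies $\|M\|_{L^p}\le C_p\Gamma^C$ for every $p$. To see this, subtract the stationary solution of the linear equation, whose $H^s$ norm has Gaussian tails on the scale $\Gamma$. In the $H^s$ energy estimate for the difference, use $\|B(\omega,\omega)\|_{s-1}\le C\|\omega\|_{1/2}\|\omega\|_s$. Since $s+\frac12<s+1$, interpolation between $H$ and $H^{s+1}$ absorbs this term at polynomial cost, and (3) concludes.

Put $\beta=\|\omega\|\|\omega\|_1\ge\|\omega\|_{1/2}^2$ and $\tau=1/\lceil\Gamma^{12}\rceil$. By (3) and Cauchy–Schwarz,

$$\mathbb E\exp\Big(c\Gamma\int_0^{\sqrt\tau}\beta\Big)\le C. \tag{4}$$

By (2), $\|J_{r,t}\|\le\exp(C\int_r^t\beta)$. Parabolic smoothing on a subinterval of length $\min(t-r,M^{-2})$ then gives, for $-1\le r<t\le1$,

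$$\|J_{r,t}\|_{H\to H^s}+\|J_{r,t}^*\|_{H\to H^s}\le C\big(M+(t-r)^{-1/2}\big)^s\exp\Big(C\int_r^t\beta\Big). \tag{5}$$

Finally we use the Dirichlet quotient of [1]. If $v$ is a nonzero solution of the linearized equation and $q=\|v\|^2/\|v\|_{-1}^2$, then

$$\dot q\le\frac{\|L_\omega v\|_{-1}^2}{2\|v\|_{-1}^2}\le C\beta q,\qquad \frac d{dt}\log\|v\|_{-1}\ge-2q-C\beta.$$

Hence $J_{r,t}$ is injective. With $\mathsf c=\sqrt2\cos x$, it also follows from (4) that

$$\big\|\log\|J_{0,t}\mathsf c\|\big\|_{L^4}+\|X(t)\|_{L^4}\le C\qquad(0\le t\le\sqrt\tau). \tag{6}$$

## 3. Proof of Theorem 2

We show that a tangent vector coming from the past is unlikely to be nearly orthogonal to a vector determined by the future. The first step is deterministic. Qualitative results on the operators $L_h$ appear in [5, 16].

**Lemma 3.** *Let $0<\delta\le\frac12$. Suppose $\|\varphi\|,\|v\|\ge\delta$ and $\|\varphi\|_s,\|v\|_s\le\delta^{-1}$. There are complex mean-zero functions $h_i$ with $\|h_i\|_{s+2}\le\delta^{-C}$ and*

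$$|\langle\varphi,L_{h_1}L_{h_2}L_{h_3}v\rangle|\ge\delta^C.$$

*Proof.* We have $\|(\partial_x^2-\partial_y^2)\varphi\|^2+4\|\partial_x\partial_y\varphi\|^2=\|\Delta\varphi\|^2\ge\delta^2$. So there are a point $p$ and a vector $n\in\{(1,0),(1,1)\}$ with $|\partial_n\partial_{n^\perp}\varphi(p)|\ge\delta/4$.

*Choice of $h_3$.* Let $\partial=(\partial_x-i\partial_y)/2$, let $\mathcal G$ be the Green function of $\Delta$, and put $F=(\partial\mathcal G)(p-\cdot)$. Away from $p$, the function $\bar\partial F$ is constant, and $\partial^2F$ is a nonzero multiple of the Weierstrass function $\wp'(p-\cdot)$.

Let $a$ be smooth and vanish near $p$. Put $\psi=\Delta^{-1}v$ and $w=L_{\Delta a}v=\{a,v\}+\{\psi,\Delta a\}$. Integration by parts gives

$$\partial\Delta^{-1}w(p)=\int a\big(\{v,F\}+\Delta\{F,\psi\}\big)=2\int a\sum_{i}\{\partial_iF,\partial_i\psi\}=-8i\int a\,\partial^2F\,\bar\partial^2\psi.$$

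Since $\|\bar\partial^2\psi\|=\|v\|/4$, the set where $|\bar\partial^2\psi|\ge\delta/8$ has measure at least $c\delta^4$. Choose a point of this set at distance at least $c\delta^2$ from the pole and the three simple zeros of $\partial^2F$. Let $a$ be a bump of mass one and radius $\delta^C$ at this point, and let $h_3=\Delta a$. After enlarging $C$, we have $|\nabla\Delta^{-1}w(p)|\ge\delta^C$ and $\|w\|_{s-1}\le\delta^{-C}$.

Replacing $n$ by $n^\perp$ if necessary, the function

$$\Psi=(\partial_n\partial_{n^\perp}\varphi)\,(\partial_{n^\perp}\Delta^{-1}w)$$

satisfies $|\Psi(p)|\ge\delta^C$. Its $H^2$ norm is at most $\delta^{-C}$. Write $e_k$ for the Fourier exponentials. Then $|\int\Psi e_m|\ge\delta^C$ for some $|m|\le\delta^{-C}$, again after enlarging $C$.

*Choice of $h_1,h_2$.* We have $L_{\Delta e_j}e_k=-(j\times k)(1-|j|^2/|k|^2)e_{j+k}$. Take $j=rn$ with $r$ a large integer, and put $l=k+m$. Then $r^{-3}L_{\Delta e_{m-j}}L_{\Delta e_j}e_k$ is $e_l$ times

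$$(n\times k)\Big(\frac1{r^2}-\frac{|n|^2}{|k|^2}\Big)\Big(\big(\tfrac mr-n\big)\times l\Big)\frac{l\cdot(2n+\frac{k-m}r)}{|n+\frac kr|^2},$$

interpreted as zero if $k=-j$. This coefficient equals

$$2(n\times k)(n\times l)(n\cdot l)/|k|^2+O\big(r^{-1}(|k|+|m|)^8\big).$$

For $|k|+|m|\le r/2$ this is Taylor's formula. Otherwise it follows from $|n+k/r|\ge1/r$.

The leading term is a constant multiple of the symbol of $\partial_n\partial_{n^\perp}\circ e_m\circ\partial_{n^\perp}\Delta^{-1}$. Therefore

$$r^{-3}|\langle\varphi,L_{\Delta e_{m-j}}L_{\Delta e_j}w\rangle|=2\Big|\int\Psi e_m\Big|+O(r^{-1}\delta^{-C}).$$

Take $r$ comparable to a large power of $1/\delta$. ∎

Now let $v$ be a random unit vector determined by $(\omega_t)_{t\le-\tau}$, and put $v_t=J_{-\tau,t}v$. By (4), (5) and Chebyshev's inequality, the event

$$\Omega_\delta=\Big\{M\le\delta^{-1},\ \sup_{-\tau/2\le t\le0}\|v_t\|_s\le\delta^{-1}\Big\}$$

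has probability at least $1-\delta/8$ whenever $\delta\le\Gamma^{-C}$.

**Lemma 4.** *Let $\phi$ be determined by $(\omega_t)_{t\ge0}$, with $\|\phi\|\le1$. Let $h$ be real and deterministic, with $\|h\|_s\le1$. For $\delta\le\Gamma^{-C}$,*

$$\mathbb P\big(|\langle\phi,v_0\rangle|\le\delta^{17},\ |\langle\phi,L_hv_0\rangle|\ge\delta\big)\le\delta.$$

*Proof.* Choose a smooth $0\le\chi\le1$ supported in $[-\delta^5,0]$, with $\int\chi=\delta^5/2$ and $|\chi'|\le C\delta^{-5}$. For $1\le j\le\lceil4/\delta\rceil$, solve

$$\partial_t\rho=\Delta\rho-L_\omega\rho-\chi B(\rho,\rho),\qquad\rho(-\delta^5)=j\delta^{10}h.$$

The path $\omega^j=\omega+\chi\rho$ solves (1) with the additional adapted force $\chi'\rho$. It agrees with $\omega$ outside $[-\delta^5,0]$, so it determines the same $v$ and $\phi$.

On $\Omega_\delta$, the $H^s$ energy estimate gives $\sup\|\rho\|_s^2+\int\|\rho\|_{\alpha}^2\le Cj^2\delta^{20}$. Hence $\int\|Q^{-1}\chi'\rho\|^2\le C\Gamma^2\delta^8$ there. Switch off the additional force if this bound is exceeded. By Girsanov's theorem, the laws of $\omega^j$ and $\omega$ then differ by at most $C\Gamma\delta^4$ in total variation.

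Let $v^j$ be the tangent vector along $\omega^j$. On $\Omega_\delta$, the difference $d=v^j-v$ solves

$$\partial_td=\Delta d-L_\omega d-\chi L_\rho v^j,\qquad d(-\delta^5)=0.$$

On $[-\delta^5,0]$, the equations and (2) give $\|v^j\|_s\le C/\delta$ and

$$\|d\|_{s-1}\le Cj\delta^{14},\qquad\|\rho-j\delta^{10}h\|_3\le Cj\delta^{14},\qquad\|v^j-v_0\|_3\le C\delta^3.$$

Integrating the equation for $d$, we obtain in $H$

$$v_0^j=v_0-\tfrac12j\delta^{15}L_hv_0+O(\delta^{17}).$$

Let $\mathcal U$ be the set of paths described in the lemma. Suppose that $\Omega_\delta$ occurs and $\omega^j\in\mathcal U$. Then $|\langle\phi,L_hv_0\rangle|\ge\delta/2$. For $i\neq j$ it follows that

$$|\langle\phi,v_0^i-v_0^j\rangle|\ge\delta^{16}/4-C\delta^{17}>2\delta^{17},$$

so $\omega^i\notin\mathcal U$. The events $\Omega_\delta\cap\{\omega^j\in\mathcal U\}$ are thus disjoint, and one of them has probability at most $\delta/4$. Hence $\mathbb P(\omega\in\mathcal U)\le\delta/4+\delta/8+C\Gamma\delta^4\le\delta$. ∎

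**Proposition 5.** *There is $C_1\geq 1$ such that, if $\varphi\ne0$ is determined by $(\omega_t)_{t\ge0}$ and $\|\varphi\|_s\le1$, then*

$$\log|\langle\varphi,v_0\rangle|\ge C_1\big(\log\|\varphi\|+\log\|v_0\|\big)-Z,\qquad\|Z\|_{L^4}\le C\log\Gamma.$$

*Proof.* Let $h^k$ be the real Fourier modes, normalized in $H^s$. Put $m_0=|\langle\varphi,v_0\rangle|$ and

$$m_j=\sup_{k_1,\dots,k_j}|\langle\varphi,L_{h^{k_1}}\cdots L_{h^{k_j}}v_0\rangle|\qquad(j=1,2,3).$$

By (2), each term is at most $C\|v_0\|_s\prod|k_i|^{-1}$. Let $\eta\le\Gamma^{-C}$. On $\Omega_\eta$, only the $O(\eta^{-18})$ terms with all $|k_i|\le\eta^{-3}$ can exceed $\eta$.

Apply Lemma 4 to each of these terms in $m_{j+1}$. Take $\delta=\eta^{20}$, $h=h^{k_{j+1}}$, and $\phi$ a fixed multiple of $L^*_{h^{k_j}}\cdots L^*_{h^{k_1}}\varphi$. This gives

$$\mathbb P(m_j\le\eta^C,\ m_{j+1}>\eta)\le\eta\qquad(j=0,1,2).$$

On $\Omega_\delta\cap\{\|\varphi\|,\|v_0\|\ge\delta\}$, Lemma 3 and Fourier expansion of the $h_i$ give $m_3>\delta^C$. Using the last display three times, we obtain

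$$\mathbb P\big(\|\varphi\|\ge\delta,\ \|v_0\|\ge\delta,\ m_0\le\delta^{C_1}\big)\le\delta\qquad(\delta\le\Gamma^{-C}).$$

Sum this over dyadic $\delta\le\delta_0$, where $\delta_0\le\Gamma^{-C}$. With probability at least $1-2\delta_0$,

$$m_0\ge\big(\tfrac12\delta_0\min(\|\varphi\|,\|v_0\|)\big)^{C_1}.$$

Finally, $\log\min(\|\varphi\|,\|v_0\|)\ge\log\|\varphi\|+\log\|v_0\|-\log^+\|v_0\|$, and (6) bounds the last term in $L^4$. ∎

*Proof of Theorem 2.* Put $a_n=\log\|J_{0,n\tau}\mathsf c\|$ and $X_{n,m}=\log\|J_{n\tau,(n+m)\tau}\|$. Fix $n,m\ge1$. Choose a unit vector $e$, as a measurable function of $J_{n\tau,(n+m)\tau}$, such that $\|J^*_{n\tau,(n+m)\tau}e\|\ge\frac12\exp X_{n,m}$. Apply Proposition 5 at time $n\tau$, with $v$ the normalization of $J_{0,(n-1)\tau}\mathsf c$ and

$$\varphi=\frac{J^*_{n\tau,(n+m)\tau}e}{\big(1+\|J^*_{n\tau,(n+1)\tau}\|_{H\to H^s}\big)\exp X_{n+1,m-1}}.$$

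Use $\exp a_{n+m}\ge|\langle e,J_{0,(n+m)\tau}\mathsf c\rangle|$ and (5). With $C_0=C_1-1$ we obtain

$$a_{n+m}\ge a_n+X_{n,m}-C_0(a_{n-1}-a_n)-C_0(X_{n+1,m-1}-X_{n,m})-Z_{n,m}, \tag{7}$$

where $\|Z_{n,m}\|_{L^4}\le C\log\Gamma$. Induction with $m=1$, together with (6) and subadditivity, shows that all $a_n$ and $X_{n,m}$ lie in $L^4$.

(a) Fix $\lambda>\max(\lambda_1,0)$. The sequences $\mathbb Ea_n-\lambda\tau n$ and $\mathbb EX_{0,m}-\lambda\tau m$ tend to $-\infty$. Let $n\ge1$ and $m\ge0$ be their respective maximizers. If $m=0$, the second maximum is zero. Otherwise, maximality and stationarity give

$$\mathbb E(a_{n+m}-a_n)\le\lambda\tau m,\qquad\mathbb E(a_{n-1}-a_n)\le C,\qquad\mathbb E(X_{n+1,m-1}-X_{n,m})\le0.$$

For $n=1$, the middle inequality comes from (6). Taking expectations in (7) yields $\mathbb EX_{0,m}-\lambda\tau m\le C\log\Gamma$. Hence $\mathbb EX(T)\le\lambda T+C\log\Gamma$ for every integer $T$. Let $\lambda$ decrease to $\max(\lambda_1,0)$.

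(b) Let $p\in\{2,4\}$ and $m>2C_0$. Put $z=C(\log\Gamma+\max_{j\le m}\|X_{0,j}\|_{L^p})$. We claim that

$$\|X_{0,n'}\|_{L^p}\le Cz(1+n'/m)\qquad(n'\ge1). \tag{8}$$

Subadditivity bounds the positive part. For the negative part, take a random weight $w\ge0$ of norm one in the dual of $L^p$. Set $A_n=\mathbb E[wa_n]$ and $\lambda=2z/m$. Let $n$ maximize $A_n+\lambda n$ over $1\le n\le n'$. By (7), using (6) if $n=1$,

$$A_{n+j}\ge A_n-C_0\lambda-z>A_n-2z\qquad(1\le j\le m).$$

Maximality therefore forces $n+m>n'$. Thus $A_{n'}\ge A_n-2z\ge A_1-\lambda n'-2z$. Since $X_{0,n'}\ge a_{n'}$, duality gives (8).

First apply (8) with $p=4$ and $m=\lfloor2C_0\rfloor+1$. By (6), $\|X_{0,j}\|_{L^4}\le\Gamma^C$ for $j\le1/\tau$. Under the hypothesis of (b), with a sufficiently large exponent, Hölder's inequality then gives $\|X_{0,j}\|_{L^2}\le A+1$ for these $j$. Now apply (8) with $p=2$ and $m=1/\tau$. ∎

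## 4. The critical layer

We turn to Theorem 1. Write the solution of (1) as $\nu\omega(\nu t)$. Then $\omega$ solves (1) with viscosity one and force

$$N^3\cos y+N^{-1/2}g+f_2,\qquad g=SN^{1/2}\sum_{\varepsilon N\le j\le2\varepsilon N}\sin2jy,\qquad\|f_2\|_s\le N^{-12}.$$

The noise amplitude is $N$ on the modes $(\pm1,0)$, and at most $N^{-12}|k|^{-\alpha}$ on the others. We must show that the rescaled exponent is at least $\Lambda$.

In this section $N$ is large, and constants are independent of $N$ and $S$. The function $h_0=-\Delta^{-1}g$ satisfies $\|h_0\|_1+N\|h_0\|\le CS$.

Let $E_1=\operatorname{span}(\cos x,\sin x)$, $E_2=\operatorname{span}(\cos y,\sin y)$ and $E=E_1\oplus E_2$. The corresponding projections are $P_1,P_2,P$. We write $|\cdot|$ for the norm on $E$. We identify $E_1$ with $\mathbb C$ through the orthonormal basis $\mathsf c=\sqrt2\cos x$, $\mathsf s=\sqrt2\sin x$.

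The operator $K=1+\Delta^{-1}$ vanishes on $E$ and satisfies $\frac12\le K\le1$ on $E^\perp$. For $z\in E$ and $\eta\in E^\perp$,

$$-B(z+\eta,z+\eta)=\{z,K\eta\}-B(\eta,\eta). \tag{9}$$

For $\zeta\in E$ and $h\in E^\perp$, define

$$\mathcal A_\zeta h=\Delta h+\{N^3\cos y+N\zeta,\,Kh\}.$$

The basic cancellations are

$$\langle\mathcal A_\zeta h,Kh\rangle\le-\tfrac12\|h\|_1^2,\qquad\langle B(h,h),Kh\rangle=0. \tag{10}$$

Write $r_{\ne}$ for a function $r$ minus its average in $x$. For $1\le D\le N^2$, put

$$n=\lceil N/\sqrt D\rceil,\qquad[r]_D=\|r\|_1+n\|r_{\ne}\|.$$

**Lemma 6.** *For each unit vector $e\in E_1$ there is a smooth $p_e$, depending on $D$, such that $Pp_e=N^{-3/2}e$, $\|p_e\|\le C/N$, $[p_e]_D\le C$, and*

$$|\langle\mathcal A_\zeta h,p_e\rangle|\le CD^{3/4}\|h\|_1\qquad(|\zeta|\le D).$$

*Proof.* Take $p_e=N^{-3/2}e(x)V(y)$, where $\hat V(j)=\min(1,(2-|j|/n)_+)$. Then $\|p_e\|\le CN^{-3/2}n^{1/2}$ and $[p_e]_D\le CN^{-3/2}n^{3/2}$.

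The Fourier coefficients of $V\sin y$ are $O(1/n)$ and are supported in $n\le|j|\le2n$. Hence

$$\|\{N^3\cos y+N\zeta,p_e\}\|_{-1}\le CN^{3/2}n^{-3/2}+CND\|p_e\|\le CD^{3/4}.$$

Integration by parts finishes the proof. ∎

**Lemma 7.** *Let $b\in E_1$ with $|b|\le D$. Then $(1-P)\mathcal A_b$ is an isomorphism from $(H^1\cap E^\perp,[\cdot]_D)$ onto its dual, and its inverse has norm at most $C$.*

*Proof.* Invertibility follows from (10) and the Lax–Milgram lemma. Put $F=\mathcal A_bh$ and $q=Kh$. Let $F_*$ be the dual norm of $(1-P)F$. In Fourier variables,

$$\tfrac12kN^3(q_{k,j-1}-q_{k,j+1})=F_{k,j}+(k^2+j^2)h_{k,j}-N(\partial_xb\,\partial_yq)_{k,j}. \tag{11}$$

On the set $0<|k|\le n$, $0<|j|\le3n$, the differences $q_{k,j-1}-q_{k,j+1}$ therefore have $\ell^2$ norm at most

$$\delta:=CN^{-3}\big(nF_*+n\|h\|_1+ND\|h\|_1\big).$$

For $0\le j\le n$, write $q_{k,j}$ as $q_{k,j+2n}$ plus $n$ such differences. Argue symmetrically for $-n\le j<0$. The modes with $|k|>n$ or $|j|>n$ have norm at most $\|h\|_1/n$. Consequently,

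$$n\|h_{\ne}\|\le C\|h\|_1+Cn^2\delta\le C(F_*+\|h\|_1).$$

Also $\|h\|_1^2\le2F_*[h]_D$ by (10). Together these give $[h]_D\le CF_*$. ∎

For $b\in E_1$ with $|b|\le2N$, define $h_*(b)\in E^\perp$ and $\mu(b)\in E$ by

$$\mathcal A_bh_*+g=N^{3/2}\mu.$$

For a unit vector $e\in E_1$, define the adjoint profile $w_e(b)$ by

$$Pw_e=N^{-3/2}e,\qquad\langle\mathcal A_b\theta,w_e\rangle=0\quad\text{for all }\theta\in H^1\cap E^\perp.$$

By Lemma 7 these objects exist, are unique, and are smooth in $b$. Pairing the equation for $h_*$ and its derivative with $w_e$ gives

$$\langle\mu,e\rangle=\langle g,w_e\rangle,\qquad\langle\mu'(b)\xi,e\rangle=N\langle\{\xi,Kh_*\},w_e\rangle\quad(\xi\in E_1). \tag{12}$$

**Proposition 8.** *Let $D=1+|b|$ and $i=0,1,2$.*

*(a) We have $[\partial_b^ih_*]_D\le CSD^{i/2}$, $\ [\partial_b^iw_e]_D\le CD^{3/4+i/2}$ and $|\partial_b^i\mu|\le CSD^{3/4+i/2}$.*

*(b) We have $\mu(b)=\mathrm iS\,m(|b|)\,b\in E_1$ for a real function $m$ independent of $S$.*

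*(c) We have $\|\partial_b^ih_*\|\le CSD^CN^{-1}$ and $\|\partial_b^iw_e\|\le CD^CN^{-1/2}$.*

*(d) If $\varepsilon$ is a sufficiently small absolute constant, there is an interval $\mathcal I\subset[c,C]$ of length at least $c$ on which $|rm'(r)|\ge c$.*

*Proof.* We start with (b). Translations in $x$ rotate $E_1$, so it suffices to take $b=r\mathsf c$. The reflection $(x,y)\mapsto(-x,-y)$ commutes with $\mathcal A_b$ and changes the sign of $g$. Thus $h_*$ and $\mu$ are odd.

The map $a(x,y)\mapsto-a(x+\pi,\pi-y)$ also commutes with $\mathcal A_b$. It fixes $g$, and hence it fixes $h_*$ and $\mu$. Therefore $\mu\in\mathbb R\mathsf s$, which proves (b). The same two symmetries show that the $x$-average of $h_*$ contains only even frequencies.

(a) Lemmas 6 and 7 give the first two bounds for $i=0$. For $w_e$, apply the adjoint of the inverse in Lemma 7 to the equation for $w_e-p_e$. For $\xi\in E_1$, splitting off the $x$-averages gives

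$$N|\langle\{\xi,K\theta\},r\rangle|\le CN|\xi|\big(\|\theta\|_1\|r_{\ne}\|+\|\theta_{\ne}\|\|r\|_1\big)\le C\sqrt D\,|\xi|\,[\theta]_D[r]_D.$$

So each derivative in $b$ costs a factor $C\sqrt D$. The bounds on $\mu$ follow from (12).

(c) In this part, $O(\cdot)$ may contain factors $CD^C$, and a factor $S$ when it refers to $h_*$. By (a), only the $x$-averages need to be estimated. Put $q=Kh_*$. The equation for the mode $(0,j)$, $|j|\ge2$, gives

$$|(h_*-h_0)_{0,j}|\le CND\sum_\pm|q_{\pm1,j}|/|j|. \tag{13}$$

The frequencies $|j|>N$ contribute $O(\|q_{\ne}\|)=O(N^{-1})$ to the $\ell^2$ norm.

By (11), the differences $q_{\pm1,j-1}-q_{\pm1,j+1}$ for $0<|j|\le2N$ have $\ell^2$ norm $O(N^{-2})$. Only even $j$ matter in (13), and $q_{\pm1,0}=0$. By the discrete Hardy inequality, the sequence $q_{\pm1,j}/j$ has $\ell^2$ norm $O(N^{-2})$ over even $0<|j|\le N$. Thus $\|h_*\|=O(N^{-1})$.

The function $w=w_e$ solves $(1-P)(\Delta w-K\{N^3\cos y+Nb,w\})=0$. So (13) holds with $w$ in place of both $h_*-h_0$ and $q$, and the differences of $w_{\pm1,j}$ are again $O(N^{-2})$ in $\ell^2$.

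Consider the entries $w_{\pm1,j}$ with $0<|j|\le2N$ and with fixed sign and parity of $j$. Their total variation is $O(N^{-3/2})$. One of them is $O(N^{-3/2})$, because $\|w_{\ne}\|=O(N^{-1})$. Hence all are $O(N^{-3/2})$, and (13) gives $\|w\|=O(N^{-1/2})$.

Differentiating the Fourier equations in $b$ only adds terms of the same form containing lower derivatives. The same argument therefore covers $i=1,2$.

(d) Take $b=0$ and $w=w_{\mathsf s}$. Then $\|w\|_1\le C$, with $C$ independent of $\varepsilon$. Summing the recurrence for $w$ gives

$$|w_{\pm1,j}-w_{\pm1,0}|\le CN^{-3}|j|^{3/2}\qquad(j\text{ even}).$$

So the $x$-average of $\mathsf sw$ has Fourier coefficients $N^{-3/2}(1+O(\varepsilon^{3/2}))$ at even $|j|\le4\varepsilon N$. By (12),

$$m(0)=-\frac NS\langle\mathsf s\,\partial_yKh_0,w\rangle=-\sum_{\varepsilon N\le j\le2\varepsilon N}\frac{1-(2j)^{-2}}{2j}\big(1+O(\varepsilon^{3/2})\big).$$

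Since $\frac12\log2>\frac14$, we can fix $\varepsilon$ so that $|m(0)|\ge\frac14$ for all large $N$.

By (a), $|m(r)|\le Cr^{-1/4}$ for $r\ge1$, and $(rm)''$ is bounded on bounded intervals, uniformly in $N$. So there are absolute constants $0<r_0<r_1$ with $|m(r_0)|\ge\frac15$ and $|m(r_1)|\le\frac1{10}$. On $[r_0,r_1]$ the function $m''$ is uniformly bounded. The mean value theorem gives (d). ∎

## 5. Growth for the reduced diffusion

Multiply $m$ by a smooth cutoff that equals one on $[0,N]$ and zero beyond $2N$. The bounds on $\mu$ in Proposition 8(a) then hold on all of $\mathbb C$. Let $\Phi_t$ be the stochastic flow of

$$db=(-b+\mu(b))\,dt+dW, \tag{14}$$

where from now on $W$ is the standard Brownian motion in $E_1$.

**Lemma 9.** *Given $\Lambda$, there are $S$, $C_*$ and an integer $T_1$, all independent of $N$, with the following property. For every $b$ and every unit vector $\xi$, the variable*

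$$\eta=\log|\Phi_{T_1}'(b)\xi|-C_*\big(|\Phi_{T_1}(b)|^2-|b|^2\big)$$

*satisfies $\mathbb E\eta\ge(\Lambda+1)T_1+1$ and $\|\eta\|_{L^p}\le C_p(1+|b|^2)$ for all $p<\infty$.*

*Proof.* By continuity we may assume $b\ne0$. Write $\Phi_t(b)=r_te^{\mathrm i\vartheta_t}$. The process $r$ is the modulus of a planar Ornstein–Uhlenbeck process, and its law does not depend on $S$ or $N$. Together with $|\mu'|\le CS(1+r)^{5/4}$, this gives the moment bound.

We have $d\vartheta=Sm(r)\,dt+r^{-1}d\widetilde W$, where $\widetilde W$ is a real Brownian motion independent of $r$. Write $\Phi_t'(b)\xi=|\xi_t|e^{\mathrm i(\vartheta_t+\phi_t)}$ and $G=Srm'(r)$. Then

$$\frac d{dt}\log|\xi_t|=-1+G\sin\phi\cos\phi,\qquad d\phi=G\cos^2\phi\,dt-r^{-1}d\widetilde W.$$

Condition on the path $r$. For $t>0$, the angle $\phi_t$ has a smooth positive density $p_t$ with respect to normalized measure on the circle. Put

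$$\mathcal H(t)=\int p_t\log p_t\ge0,\qquad I(t)=\int (p_t')^2/p_t.$$

The Fokker–Planck equation gives $\dot{\mathcal H}=2G\int p_t\sin\phi\cos\phi-I/(2r^2)$. Hence, for $0<t<1\le T$,

$$\mathbb E[\log|\xi_T|\mid r]\ge-T-\int_0^1|G|-\tfrac12\mathcal H(t)+\int_t^T\frac I{4r^2}.$$

Since $\sup p_t\le1+2\pi\sqrt I$, Young's inequality gives

$$\tfrac12\mathcal H(t)\le CI^{1/4}\le\frac{tI}{8r^2}+C(r^2/t)^{1/3}.$$

Average over $t\in(0,1)$. The term $tI/(8r^2)$ is absorbed by the averaged integral of $I/(4r^2)$. Taking expectations,

$$\mathbb E\log|\xi_T|\ge-T-C_S(1+|b|^2)+\mathbb E\int_1^T\frac I{4r^2}. \tag{15}$$

Suppose that $r\in\mathcal I$ throughout $[j,j+1]$. Then $G$ has constant sign there, and $cS\le|G|\le CS$. Put $a=\int_j^{j+1}\!\int p_t\cos^2\phi$.

Given $\delta>0$, choose a smooth periodic function $k$ with $k'\cos^2\phi\ge\cos^2\phi-\delta$. For example, let $1-k'$ be a narrow bump of mean one at $\pi/2$. We have

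$$\frac d{dt}\int kp_t=G\int p_tk'\cos^2\phi+O_\delta(1).$$

Integration over $[j,j+1]$ gives $a\le C\delta+C_\delta/S$. So $a\to0$ uniformly as $S\to\infty$.

On the other hand, $\int p_t(1-2\cos^2\phi)=\int p_t'\sin\phi\cos\phi$. By Cauchy–Schwarz, $(1-2a)^2\le a\int_j^{j+1}I$. Thus $\int_j^{j+1}I/(4r^2)\to\infty$ uniformly as $S\to\infty$.

For $j\ge1+\log(1+|b|)$, the probability that $r$ stays in $\mathcal I$ during $[j,j+1]$ is bounded below by an absolute positive constant. For large $S$, (15) therefore gives

$$\mathbb E\log|\xi_T|\ge(\Lambda+2)T-C'(1+|b|^2)\qquad(T\ge1).$$

Finally, $\mathbb E|\Phi_T(b)|^2\le e^{-2T}|b|^2+1$. Take $C_*=2C'$ and $T_1\ge3C'+1$. ∎

## 6. Reduction of the flow and its derivative

Fix $S$ as in Lemma 9. Constants may now depend on $\alpha,\kappa,\Lambda$. Put $\ell=\log N$, and write $a\lesssim b$ for $a\le C\ell^Cb$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-p})$ for every $p$. When we apply a martingale estimate, we stop at the first failure of the bounds already established.

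Let $Z$ be the stationary solution of the linear heat equation driven by $f_2$ and by the noise outside $E_1$. Let $O$ be the stationary solution of $dO=-O\,dt+dW$ in $E_1$. Let $O_*$ be the supremum of $|O|$ on $[-\ell^4,2\ell^2]$. By (3) with $\Gamma$ replaced by $CN^3$, and by Gaussian tail bounds, w.o.p. on this interval,

$$\|\omega\|\le N^4,\qquad\|Z\|_s\le N^{-11},\qquad O_*\le\ell^{3/5}. \tag{16}$$

The replacement in (3) is allowed because that estimate uses only the $L^2$ norm of the force and the trace of $Q^2$.

Decompose

$$\omega=N^3\cos y+N\zeta+N^{-1/2}h+Z,\qquad\zeta\in E,\ h\in E^\perp.$$

By (9),

$$d(N^{3/2}\zeta+h)=\big(-N^{3/2}\zeta+\mathcal A_\zeta h+g+R\big)dt+N^{3/2}dW. \tag{17}$$

Here $R=-N^{-1/2}B(h,h)+R_0$, with $R_0=-N^{1/2}(L_Z\omega-B(Z,Z))$. On (16), $\|R_0\|_{-1}\le N^{-6}$. Since $\{\cos y,Kh\}$ has zero $x$-average,

$$\Big|\frac d{dt}P_2\zeta+P_2\zeta\Big|\le CN^{-1/2}|\zeta|\|h\|+CN^{-2}\|h\|^2+N^{-6}. \tag{18}$$

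**Lemma 10.** *On the event (16), throughout $[-\ell^2,2\ell^2]$,*

$$\|h\|^2+\int_{t-1}^t\|h\|_1^2\le C,\qquad|\zeta|\le C(1+O_*).$$

*Proof.* Pair (17) with $Kh$ and use (10). This gives $\frac d{dt}\langle h,Kh\rangle+\frac12\|h\|_1^2\le C$. So the first bound holds after waiting a time $\ell^2$.

The $E$-component of (17) now gives

$$\Big|\frac d{dt}(\zeta-O)+(\zeta-O)\Big|\le CN^{3/2}+CN^{-1/2}|\zeta|.$$

After a further time $\ell^2$, we have $|\zeta|\le CN^{3/2}$.

Suppose that $|\zeta|\le D$ from some time on, where $1\le D\le N^2$. Pair (17) with $p_e$ from Lemma 6. The quantity $a=\langle\zeta-O,e\rangle+\langle h,p_e\rangle$ satisfies

$$|\dot a+a|\le CD^{3/4}(1+\|h\|_1).$$

Together with (18), this gives $|\zeta|\le O_*+CD^{3/4}$ after a further time $\ell^2$. At most $\ell$ iterations prove the second bound. ∎

Fix $D=C\ell^{3/5}$ and the corresponding functions $p_e$. Define

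$$b=P_1\zeta+\sum_{e=\mathsf c,\mathsf s}\langle h,p_e\rangle e,\qquad d=\zeta-b,\qquad\tilde h=h-h_*(b).$$

On (16) we have $|b|\le C\ell^{3/5}$, so Proposition 8 gives

$$|\mu'(b)|\le C\ell^{3/4}=o(\log N). \tag{19}$$

**Proposition 11.** *W.o.p., on $[0,2\ell^2]$ we have $db=(-b+\mu(b)+\rho)\,dt+dW$, where*

$$\|h\|\lesssim N^{-1},\qquad|d|\lesssim N^{-5/4},\qquad|\rho|\lesssim\|\tilde h\|_1+N^{-1},\qquad\int_{t-1}^t\|\tilde h\|_1^2\lesssim N^{-2}.$$

*Proof.* We have $|d|\le|P_2\zeta|+C\|h\|/N$ and

$$\mathcal A_\zeta h+g=\mathcal A_\zeta\tilde h+N\{d,Kh_*\}+N^{3/2}\mu(b).$$

By Proposition 8 and Lemma 10,

$$\|N\{d,Kh_*\}\|_{-1}\le CN|d|\|h_*\|\lesssim|d|,$$

$$\|R\|_{-1}\le CN^{-1/2}\|h\|\|h\|_1+N^{-6}\lesssim N^{-1/2}\|\tilde h\|_1+N^{-1}.$$

Pairing (17) with $p_e$ gives the equation for $b$, with $|\rho|\lesssim\|\tilde h\|_1+|P_2\zeta|+N^{-1}$.

By Itô's formula and Proposition 8(c),

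$$d\tilde h=\big((1-P)\mathcal A_\zeta\tilde h+F\big)dt-\partial_bh_*\,dW,\qquad\|F\|_{-1}\lesssim N^{-1}+|P_2\zeta|+N^{-1/2}\|\tilde h\|_1.$$

Put $\mathcal E=\langle\tilde h,K\tilde h\rangle+N^{1/2}|P_2\zeta|^2$. Apply (10) and (18). The cross terms are $\lesssim|P_2\zeta|\|\tilde h\|_1\le N^{-1/4}(\mathcal E+\|\tilde h\|_1^2)$, so they can be absorbed. For some deterministic $\sigma\lesssim N^{-2}$ and a local martingale $\mathcal M$, we obtain

$$d\mathcal E\le\big(-c\mathcal E-c\|\tilde h\|_1^2+\sigma\big)dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le\sigma\mathcal E\,dt.$$

At time $-\ell^2$ we have $\mathcal E\le N$. Apply Itô's formula to $\mathcal E^p$ with $p=\lceil\ell^2\rceil$, killing the process when the earlier bounds fail. This gives $\mathbb E\mathcal E(t)^p\le(Cp\sigma)^p$ for $t\ge-1$.

By Markov's inequality, w.o.p. $\mathcal E\lesssim N^{-2}$ at all the relevant integer times. The exponential martingale inequality on unit intervals then gives $\mathcal E+\int_{t-1}^t\|\tilde h\|_1^2\lesssim N^{-2}$ throughout. All the stated bounds follow. ∎

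We now linearize. Write a tangent vector as $v=N\xi+N^{-1/2}\theta$, with $\xi\in E$ and $\theta\in E^\perp$. Then

$$\partial_t(N^{3/2}\xi+\theta)=-N^{3/2}\xi+\mathcal A_\zeta\theta+N\{\xi,Kh\}+R', \tag{20}$$

where $R'=-N^{-1/2}L_h\theta-N^{1/2}L_Zv$.

Put $\gamma=1+N^{3/4}\|\tilde h\|_1$. On the event of Proposition 11 we have $\int_{t-1}^t\gamma^2\le C$, and (2) gives

$$\|R'\|_{-1}\le CN^{-1/2}\gamma\|\theta\|+N^{-6}|\xi|.$$

Also $\|N\{\xi,Kh\}\|_{-1}\lesssim|\xi|$. Pairing (20) with $K\theta$, and projecting it onto $E_2$, we get

$$\frac d{dt}\langle\theta,K\theta\rangle+\tfrac12\|\theta\|_1^2\lesssim|\xi|^2+N^{-1}\gamma^2\|\theta\|^2,\qquad\Big|\frac d{dt}P_2\xi+P_2\xi\Big|\lesssim N^{-1/2}\big(\gamma\|\theta\|+|\xi|\big). \tag{21}$$

Consider the solution with $\xi(0)=\mathsf c$ and $\theta(0)=0$. Define its *wave component* by

$$Y=P_1\xi+\sum_{e=\mathsf c,\mathsf s}\langle\theta,w_e(b)\rangle e.$$

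Put $t_n=nT_1$, $b_n=b(t_n)$, $Y_n=Y(t_n)$ and $Y_n^*=\max_{j\le n}|Y_j|$. Let $\Phi^n$ be the flow of (14) driven by $W(t_n+\cdot)-W(t_n)$. Let $M^n_t$ be the derivative of $\Phi_t^n$ at $b_n$.

**Proposition 12.** *W.o.p., for all $0\le t_n\le\ell^2$ and $0\le t\le T_1$,*

$$|b(t_n+t)-\Phi_t^n(b_n)|\le N^{-1/2},\qquad\|(M_t^n)^{\pm1}\|\le N^{o(1)},$$

$$|Y(t_n+t)-M_t^nY_n|\le N^{-1/12}Y_n^*. \tag{22}$$

*Moreover, w.o.p. $\sup_{0\le t\le1}|X(t)|\lesssim1$.*

*Proof.* The first two bounds follow from Gronwall's inequality, Proposition 11 and (19).

For (22), set

$$\Theta^2=N^{-1/4}\langle\theta,K\theta\rangle+N^{1/4}|P_2\xi|^2,\qquad V^2=|Y|^2+\Theta^2.$$

Then $\|\theta\|\le2N^{1/8}V$. By Proposition 8(c), $|Y-P_1\xi|\lesssim N^{-3/8}V$, and so $|\xi|\le2V$. From (21),

$$\frac d{dt}\Theta^2\le N^{-1/5}\gamma^2V^2. \tag{23}$$

Pair (20) with $w_e(b)$. The term $\langle\mathcal A_b\theta,w_e\rangle$ vanishes by the definition of $w_e$. By (12), $N\langle\{P_1\xi,Kh_*\},w_e\rangle=\langle\mu'(b)P_1\xi,e\rangle$. Propositions 8 and 11 bound the other terms:

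$$\begin{aligned}
N|\langle\{d,K\theta\},w_e\rangle|&\le CN|d|\|\theta\|\|w_e\|_1\lesssim N^{-1/8}V,\\
N|\langle\{P_2\xi,Kh_*\},w_e\rangle|&\le CN|P_2\xi|\|h_*\|\|w_e\|_1\lesssim N^{-1/8}V,\\
N|\langle\{\xi,K\tilde h\},w_e\rangle|&\le CN|\xi|\|\tilde h\|_1\|w_e\|\lesssim N^{-1/4}\gamma V,\\
|\langle R',w_e\rangle|&\lesssim N^{-3/8}\gamma V.
\end{aligned}$$

Itô's formula adds the term $\langle\theta,dw_e(b)\rangle$. By Proposition 8(c), its drift is $\lesssim N^{-3/8}\gamma V$ and its diffusion coefficient is $\lesssim N^{-3/8}V$. Replacing $\mu'(b)$ by $\mu'(\Phi^n(b_n))$ costs $\lesssim N^{-1/2}V$. Thus, on $[t_n,t_{n+1}]$,

$$dY=\big(-1+\mu'(\Phi^n(b_n))\big)Y\,dt+F_1\,dt+F_2\,dW,\qquad|F_1|\le N^{-1/10}\gamma V,\quad|F_2|\le N^{-1/10}V. \tag{24}$$

Apply Itô's formula to $\log V$, using (19), (23) and (24). Its drift contributes at most $C\ell^{3/4}$ on this interval. Its martingale part has quadratic variation $O(N^{-1/5})$. So w.o.p. $V\le N^{o(1)}V(t_n)$ on $[t_n,t_{n+1}]$.

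Variation of constants in (24) and the exponential martingale inequality now give, w.o.p.,

$$|Y(t_n+t)-M_t^nY_n|\le N^{-1/10+o(1)}V(t_n).$$

Since $\Theta(0)=0$, (23) gives $\Theta(t_n)\le N^{-1/10+o(1)}\max_{j<n}V(t_j)$. By induction, $V(t_n)\le2Y_n^*$. This proves (22).

For the last statement, note that

$$X(t)\ge\log|Y(t)|-C\ell. \tag{25}$$

So (22) with $n=0$ gives $X(t)\ge-C\ell$ on $[0,1]$.

For the upper bound, take an arbitrary solution of (20) and put

$$U=\sum_{e=\mathsf c,\mathsf s}\big(\langle\xi,e\rangle+\langle\theta,p_e\rangle\big)^2+|P_2\xi|^2+\langle\theta,K\theta\rangle.$$

By Lemma 6, the derivative of each expression in parentheses is $\lesssim|\xi|+\|\theta\|_1+\gamma\|\theta\|$. The dissipation in (21) absorbs $\|\theta\|_1$, so $\dot U\lesssim\gamma^2U$. This estimate is pathwise and holds for all initial vectors at once. Since $N^{-C}U\le\|v\|^2\le N^CU$, it gives $X(t)\lesssim1$ on $[0,1]$. ∎

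## 7. Proof of Theorem 1

Let $n_*=\lfloor\ell^2/T_1\rfloor$ and $T=n_*T_1$. For every $p$, we have $O_*\le\ell^{1/10}$ with probability $1-O(\ell^{-p})$. By Lemma 10, with the same probability, $|b_n|\le\ell^{1/5}$ for all $n\le n_*$.

If $|b_n|\le\ell^{1/5}$ and $Y_n\ne0$, let $\eta_n$ be the variable of Lemma 9 for the flow $\Phi^n$, the point $b_n$ and the vector $Y_n/|Y_n|$. Otherwise put $\eta_n=(\Lambda+1)T_1+1$. Conditionally on the past at time $t_n$, the variable $\eta_n$ has mean at least $(\Lambda+1)T_1+1$ and $L^p$ norm at most $C_p\ell^{2/5}$.

By Burkholder's inequality, a sum of $k$ consecutive conditionally centered variables $\eta_n$ exceeds $k/2+\ell/100$ in absolute value with probability at most

$$C_p\Big(\frac{\sqrt k\,\ell^{2/5}}{k+\ell}\Big)^p\le C_p\ell^{-p/10}.$$

Take a union bound over the at most $\ell^4$ such sums. For every $p$, with probability $1-O(\ell^{-p})$,

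$$\sum_{i=j}^{n-1}\eta_i\ge\big((\Lambda+1)T_1+\tfrac12\big)(n-j)-\frac\ell{100}\qquad(0\le j<n\le n_*). \tag{26}$$

Assume that (26), the bounds on $b_n$ and the conclusions of Proposition 12 all hold. We show by induction that $|Y_n|\ge N^{-1/20}Y_n^*$. Suppose this holds for all indices $i<n$. By (22),

$$\log|Y_{i+1}|\ge\log|M^i_{T_1}Y_i|-o(1)\qquad(i<n).$$

Sum over $j\le i<n$. The quadratic terms in $\eta_i$ telescope, up to $o(1)$ per step. The remaining boundary term is $O(\ell^{2/5})$. So (26) gives

$$\log\frac{|Y_n|}{|Y_j|}\ge(\Lambda+1)T_1(n-j)-\frac\ell{50}.$$

This closes the induction. Take $j=0$ and $n=n_*$, and use (25). We obtain

$$\mathbb P\big(X(T)\ge(\Lambda+1)T-C\ell\big)\ge1-O(\ell^{-p})\qquad\text{for every }p. \tag{27}$$

The rescaled equation satisfies the hypotheses of Theorem 2 with $\Gamma=N^C$. By Proposition 12 and Theorem 2(b), $\|X(T)\|_{L^2}\lesssim1$. By Cauchy–Schwarz with $p$ large, the exceptional event in (27) therefore contributes $o(1)$ to the expectation. Hence

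$$\mathbb EX(T)\ge(\Lambda+1)T-C\ell.$$

Since $T\sim\ell^2$, Theorem 2(a) gives

$$\max(\lambda_1,0)\ge\Lambda+1-C/\ell>\Lambda$$

for large $N$. Undoing the rescaling multiplies the exponent by $\nu$. ∎
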